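\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The cubed grid]{The cubed grid: explicit points with optimal $L^p$ cap discrepancy on spheres of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11K38, 65D32, 42B20, 52C35.}
\keywords{Spherical cap discrepancy, sums of distances, constructive spherical points.}

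\begin{abstract}
For all $d\geq2$ and all $N$ we give a formula for $N$ points on $\Sph^d$ whose $L^p$ spherical cap discrepancy has the optimal order $N^{-1/2-1/(2d)}$, with no logarithmic loss, for $p=2$ and for an interval of exponents $p>2$. On $\Sph^2$ the result holds for every $p<4$. As far as we know, the only explicit case settled before is $d=p=2$. The same points have optimal order for sums of powers of distances.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The best possible order of the spherical cap discrepancy in $L^p$ has been known for a long time, but it is usually reached by choosing points at random. This paper deals with the problem of reaching it with points that can be written down.

\subsection{Cap discrepancy and sums of distances}
Let $\sigma$ be the uniform probability measure on $\Sph^d\subset\R^{d+1}$ and let $C(v,t)=\{x\in\Sph^d:\langle x,v\rangle\geq t\}$. For a list $X=(x_1,\ldots,x_N)$ of spherical points, the $L^p$ cap discrepancy is
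\[
D_p(X)=\left(\int_{-1}^1\int_{\Sph^d}\left|\frac{\#\{j:x_j\in C(v,t)\}}{N}-\sigma(C(v,t))\right|^p d\sigma(v)\,dt\right)^{1/p},
\]
and $D_\infty(X)$ is the corresponding supremum. For $0<\alpha<2$ we also consider the deficit
\[
E_\alpha(X)=\iint\|x-y\|^\alpha\,d\sigma(x)\,d\sigma(y)-\frac1{N^2}\sum_{i,j}\|x_i-x_j\|^\alpha .
\]
By Stolarsky's invariance principle \cite{Sto}, $E_1(X)$ is a constant multiple of $D_2(X)^2$.

\subsection{The optimal order}
Beck \cite{Beck} proved that every $X$ satisfies
\begin{equation}\label{eq:beck}
D_2(X)\geq c_d\,N^{-\frac12-\frac1{2d}},
\end{equation}
and so the same lower bound holds for $D_p$, $p\geq2$. Choosing one random point in each cell of an equal area partition attains this order for every finite $p$; see \cite{Sto} for $p=2$ and \cite{BCCGT} in general. For $p=2$ it is also attained by spherical designs with the optimal order of points \cite{BSSW}. Wagner \cite{Wag} proved that $E_\alpha(X)\geq c_{d,\alpha}N^{-1-\alpha/d}$.

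\subsection{Explicit constructions}
The known bounds for $D_\infty$ of several explicit families on $\Sph^2$ are of order $N^{-1/2}$ \cite{ABD,Eta}, which is what independent random points give. The first explicit family proved to match \eqref{eq:beck} is very recent. Beltr\'an, Marzo and Ortega-Cerd\`a \cite{BMO} showed that certain regular polygons placed on parallels of $\Sph^2$ have $D_2\asymp N^{-3/4}$, and also optimal order for $E_\alpha$. Their proof is an energy computation on the two--dimensional sphere. We know of no formula that has been proved optimal for $d\geq3$, or for any $p>2$ in any dimension. For $p>2$ the invariance principle is not available.

\subsection{Main result: the cubed grid}
In Section \ref{sec:grid} we define, for every $d\geq2$ and $N\geq1$, a list $X_N$ of $N$ points on $\Sph^d$ that we call the \emph{cubed grid}. Write
\[
p_*=\frac{2d}{d-1}.
\]
We say that \emph{local smoothing holds in $\R^d$} if, for every $\varepsilon>0$,
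\begin{equation}\label{eq:LS}
\|e^{it\sqrt{-\Delta}}f\|_{L^{p_*}(\R^d\times[1,2])}\leq C_\varepsilon\|f\|_{W^{\varepsilon,p_*}(\R^d)}.
\end{equation}
This is Sogge's conjecture. It is a theorem of Guth, Wang and Zhang \cite{GWZ} for $d=2$, and it is the main result of the preprint \cite{OAI} for $d=3$.

\begin{thm}\label{thm:main}
Let $d\geq2$. The cubed grid satisfies
\begin{equation}\label{eq:main}
D_p(X_N)\leq C_{d,p}\,N^{-\frac12-\frac1{2d}}\qquad\text{for all }N\geq1
\end{equation}
in each of the following cases.
\begin{enumerate}
\item $2\leq p\leq p_d$, where $p_d>2$ depends only on $d$.
\item $2\leq p<p_*$, if local smoothing holds in $\R^d$. In particular this covers all $p<4$ on $\Sph^2$ and, by \cite{OAI}, all $p<3$ on $\Sph^3$.
\end{enumerate}
\end{thm}

Part (1) does not use \eqref{eq:LS}. By \eqref{eq:beck}, the order in \eqref{eq:main} cannot be improved.

\begin{thm}\label{thm:sob}
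Let $d/2<s<d/2+1$. For all $f\in H^s(\Sph^d)$,
\[
\left|\frac1N\sum_{x\in X_N}f(x)-\int f\,d\sigma\right|\leq C_{d,s}\,N^{-s/d}\,\|f\|_{H^s(\Sph^d)}.
\]
Consequently $E_\alpha(X_N)\leq C_{d,\alpha}N^{-1-\alpha/d}$ for $0<\alpha<2$.
\end{thm}

We do not prove \eqref{eq:main} for $p\geq p_*$, we have not optimized $p_d$, and the explicit problem for $D_\infty$ is not solved here.

The ingredients of the construction are classical: an equal area cubed sphere (see \cite{RP} for $d=2$), Rosenblatt's triangular map \cite{Ros} and Kuperberg's quadrature rule \cite{Kup}. Patches of lattices have recently been used for an energy problem on $\Sph^2$ by Steinerberger \cite{Ste}. The exponent $p_*$, and the interpolation between orthogonality and stationary phase that produces it, are known from the study of integer points in translated convex bodies \cite{BCGT}. The difference here is that caps, seen in the coordinates of the grid, can have vanishing curvature, and that there is no translation invariance to average over. We decompose each harmonic of the grid according to its distance to its own caustic, and find that the caustics impose the same restriction $p<p_*$ as the sum over harmonics.

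\subsection{Structure of the paper}
Section \ref{sec:general} studies one block of a grid and states the bounds for its discrepancy with respect to Euclidean balls. Section \ref{sec:grid} assembles the blocks into the cubed grid, and Section \ref{sec:examples} writes it out in low dimensions. All the proofs are in Section \ref{sec:proofs}, except for a uniform stationary phase estimate that is in Appendix \ref{app}.

We write $e(t)=e^{2\pi it}$ and $s_0=(d+1)/2$. Constants implied by $\lesssim$ never depend on $N$, on the block, or on the parameters $n,T,L,\delta,j$ below.

\section{A general construction and a bound for its discrepancy}\label{sec:general}

Put
\[
\ell=\lceil(d-2)/4\rceil,\qquad r=2\ell+2,\qquad J=2^\ell,
\]
so that $r\geq d/2+1>s_0$. Let $z_1,\ldots,z_\ell$ be the square roots of the zeros of
\[
\sum_{j=0}^{\ell}\frac{(-1)^j\,x^{\ell-j}}{(4-1)(4^2-1)\cdots(4^j-1)}.
\]
Kuperberg \cite{Kup} proved that the $J$ numbers $\pm z_1\pm\cdots\pm z_\ell$ are real, lie in $(-1,1)$, and form an equal weight quadrature rule of degree $2\ell+1$ on $[-1,1]$. Moving them affinely to $[0,1]$ gives $\tau_1,\ldots,\tau_J\in(0,1)$ with
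\begin{equation}\label{eq:rule}
\frac1J\sum_{i=1}^J\tau_i^k=\int_0^1\tau^k\,d\tau,\qquad 0\leq k<r.
\end{equation}
Any other rule with this property would serve.

The \emph{nodes} of a box $Q=\prod_{i=1}^d[a_i,a_i+h_i]$ are the $J^d$ points $(a_i+h_i\tau_{k_i})_{i=1}^d$. Let
\[
\nu_Q=\sum_{u\text{ node of }Q}\delta_u-\frac{J^d}{|Q|}\,\one_Q\,du .
\]
This measure has total variation $2J^d$, and by \eqref{eq:rule} it annihilates the polynomials of degree less than $r$.

\begin{defn}
A \emph{block of mesh $n$} is a box $B\subset[0,1]^d$ tiled by translates, called \emph{cells}, of a single box whose sides lie between $2^{-d}/n$ and $2/n$. We put $\nu_B=\sum_Q\nu_Q$, where the sum runs over the cells of $B$.
\end{defn}

\begin{prop}\label{prop:sob}
If $B$ is a block of mesh $n$ and $d/2<s<r$, then $\|\nu_B\|_{H^{-s}(\R^d)}\lesssim n^{d-s}$.
\end{prop}

We next test $\nu_B$ against balls in curved coordinates. Fix $R_0\geq1$, an open set $U\subset\R^d$, and a real analytic diffeomorphism $\Psi$ from $U$ onto an open subset of $\R^d$. Assume that
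\[
U_0=\{u\in U\cap[0,1]^d:|\Psi(u)|\leq2R_0\}\quad\text{is compact.}
\]
Let $Z=\{(c,R)\in\R^d\times[0,R_0]:|c|\leq R_0\}$ and define on $Z$ the function
\[
\Delta_B(c,R)=\nu_B\big(\{u\in U:|\Psi(u)-c|\leq R\}\big).
\]
The main result of this section splits $\Delta_B$ into a part of optimal size in $L^p$ and a part that is smaller than optimal, by a power of $n$, in $L^2$.

\begin{thm}\label{thm:split}
There is $\eta=\eta(d)>0$ such that, for every block $B$ of mesh $n$, one can write $\Delta_B=\Delta'+\Delta''$ with
\begin{align*}
\|\Delta'\|_{L^p(Z)}&\lesssim n^{\frac{d-1}2}\qquad(2\leq p<p_*),\\
\|\Delta''\|_{L^2(Z)}&\lesssim n^{\frac{d-1}2-\eta},\qquad\qquad \|\Delta''\|_{L^\infty(Z)}\lesssim n^{d-1}.
\end{align*}
\end{thm}

Local smoothing gives a bound that loses a small power of $n$.

\begin{prop}\label{prop:LS}
If local smoothing holds in $\R^d$, then $\|\Delta_B\|_{L^q(Z)}\lesssim n^{\frac{d-1}2+\varepsilon}$ for all $2\leq q<p_*$ and $\varepsilon>0$.
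\end{prop}

The gain in Theorem \ref{thm:split} pays for that loss.

\begin{cor}\label{cor:flat}
Let $p_d=2+4\eta/(d-1)$, where $\eta$ is taken so small that $p_d<p_*$. In both cases of Theorem \ref{thm:main} we have $\|\Delta_B\|_{L^p(Z)}\lesssim n^{\frac{d-1}2}$.
\end{cor}

\begin{proof}
Only $\Delta''$ has to be bounded. Interpolation between $L^2$ and $L^\infty$ gives
\[
\|\Delta''\|_p\lesssim n^{\frac{d-1}2}\;n^{-\frac{2\eta}p+\left(1-\frac2p\right)\frac{d-1}2},
\]
and the last exponent is nonpositive for $p\leq p_d$. In the second case choose $q\in(p,p_*)$. Then $\|\Delta''\|_q\leq\|\Delta_B\|_q+\|\Delta'\|_q\lesssim n^{\frac{d-1}2+\varepsilon}$. Interpolate between $L^2$ and $L^q$, with $\varepsilon$ small in terms of $p$, $q$ and $\eta$.
\end{proof}

\section{The cubed grid}\label{sec:grid}

\subsection{Equal area charts}
Radial projection of the faces of $[-1,1]^{d+1}$ divides $\Sph^d$ into $2(d+1)$ congruent pieces. One of them is the image of $[-1,1]^d$ under $y\mapsto(y,1)/\sqrt{1+|y|^2}$, a map whose area element is $G_d(y)=(1+|y|^2)^{-(d+1)/2}$. For $1\leq i\leq d$ put
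\begin{gather*}
G_{i-1}(y_1,\ldots,y_{i-1})=\int_{-1}^1G_i(y_1,\ldots,y_{i-1},t)\,dt,\\
u_i=\frac1{G_{i-1}(y_1,\ldots,y_{i-1})}\int_{-1}^{y_i}G_i(y_1,\ldots,y_{i-1},t)\,dt .
\end{gather*}
The map $y\mapsto u$ is real analytic and triangular, and $\partial u_i/\partial y_i=G_i/G_{i-1}>0$. It is thus a diffeomorphism from $\R^d$ onto an open set. It takes $[-1,1]^d$ onto $[0,1]^d$ and has Jacobian $G_d/G_0$. Let $y(u)$ be its inverse and put
\[
\Phi(u)=\frac{(y(u),1)}{\sqrt{1+|y(u)|^2}} .
\]
Moving the last coordinate to any position and choosing its sign, we get one chart $\Phi_F$ for each of the $2(d+1)$ pieces $F$. It is a real analytic diffeomorphism near $[0,1]^d$, and it carries Lebesgue measure on $[0,1]^d$ to $2(d+1)\,\sigma|_F$.

\subsection{Cutting the cube into any number of cells}
Let $K\geq1$ be an integer and let $n=\lfloor K^{1/d}\rfloor$. Keeping $n$ fixed, we define partitions $\cP_j(M)$ of $[0,1]^j$ into $M$ boxes of volume $1/M$, for $n^j\leq M\leq2^dn^j$.
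\begin{enumerate}
\item $\cP_1(M)$ consists of $M$ equal intervals.
\item For $j\geq2$ write $M=an+b$ with $0\leq b<n$. Cut the first coordinate into $b$ intervals of length $(a+1)/M$ followed by $n-b$ intervals of length $a/M$. Multiply the former by the boxes of $\cP_{j-1}(a+1)$ and the latter by those of $\cP_{j-1}(a)$.
\end{enumerate}
The values $\lfloor M/n\rfloor$ and $\lceil M/n\rceil$ that occur lie between $n^{j-1}$ and $2^dn^{j-1}$, so the recursion makes sense. The lengths in step (2) lie between $1/(2n)$ and $2/n$, and those in step (1) between $2^{-d}/n$ and $1/n$. Each use of step (2) at most doubles the number of blocks. Hence the cells of $\cP_d(K)$ form at most $2^{d-1}$ blocks of mesh $n$.

\begin{defn}
Given $N$, let $K=\lfloor N/(2(d+1)J^d)\rfloor$. The \emph{cubed grid} $X_N$ consists of the points $\Phi_F(u)$, where $F$ runs over the $2(d+1)$ pieces and $u$ over the nodes of all cells of $\cP_d(K)$. The remaining points, fewer than $2(d+1)J^d$, are placed at equal distances on the great circle of the first two coordinates. If $K=0$, all the points are of the second kind.
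\end{defn}

We may assume that $N$ is large, so that $n\asymp N^{1/d}$. By construction,
\begin{equation}\label{eq:decomp}
\sum_{x\in X_N}\delta_x-N\sigma=\sum_F\sum_B(\Phi_F)_*\nu_B+\nu_0 .
\end{equation}
The double sum has a bounded number of terms, and $\nu_0$ has bounded total variation.

\section{Concrete examples of the cubed grid}\label{sec:examples}

\subsection{The two--dimensional sphere}
Here $\ell=0$ and the only node of a cell is its center. The integrals defining the chart are elementary:
\[
u_1=\frac12+\frac3\pi\arctan\frac{y_1}{\sqrt{2+y_1^2}},\qquad u_2=\frac12+\frac{y_2\sqrt{2+y_1^2}}{2\sqrt{1+y_1^2+y_2^2}} .
\]
For $N=6n^2$ and $1\leq i,j\leq n$, put
\[
a=\tan\frac{\pi(2i-1-n)}{6n},\quad b=\frac{2j-1-n}{n},\quad y_1=\frac{\sqrt2\,a}{\sqrt{1-a^2}},\quad y_2=b\,\sqrt{\frac{1+y_1^2}{2+y_1^2-b^2}} .
\]
Then $X_N$ is obtained by normalizing the vectors $(y_1,y_2,\pm1)$, $(y_1,\pm1,y_2)$ and $(\pm1,y_1,y_2)$. By Theorem \ref{thm:main}, these points have $D_p\asymp N^{-3/4}$ for every $2\leq p<4$.

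\subsection{Dimensions three to six}
Here $\ell=1$, and \eqref{eq:rule} is the Gauss rule with nodes $\frac12\pm\frac1{2\sqrt3}$. If $N=2(d+1)(2n)^d$, the cubed grid is the image under the charts $\Phi_F$ of the $d$-th power of the set
\[
\left\{\frac1n\Big(i-\frac12\pm\frac1{2\sqrt3}\Big):1\leq i\leq n\right\}.
\]

\section{Proofs of the main results}\label{sec:proofs}

All the estimates of Section \ref{sec:general} are trivial for bounded $n$, so we take $n$ large. Fix $g_0\in C_c^\infty(U)$ equal to $1$ near $U_0$. For $T\geq1$, call a smooth function $g$ \emph{$T$-regular} if it is supported in a fixed compact set and $|\partial^\beta g|\leq C_\beta T^{|\beta|}$ for all $\beta$, with fixed constants $C_\beta$. For functions of $u$, that compact set is contained in $U$.

If $\mu$ is a measure with compact support in $U$, write
\[
\Delta[\mu](c,R)=\mu\big(\{u:|\Psi(u)-c|\leq R\}\big)=(\Psi_*\mu*\one_{B(0,R)})(c).
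\]
Thus $\Delta_B=\Delta[g_0\nu_B]$ on $Z$. For $R\leq R_0$, the Fourier transform of $\one_{B(0,R)}$ is
\[
O\big(R^d(1+R|\zeta|)^{-s_0}\big)=O\big((1+|\zeta|)^{-s_0}\big).
\]
Sobolev spaces are locally invariant under diffeomorphisms. So Plancherel's theorem gives, for $\mu$ supported in a fixed compact subset of $U$,
\begin{equation}\label{eq:planch}
\|\Delta[\mu](\cdot,R)\|_{L^2(\R^d)}\lesssim\|\mu\|_{H^{-s_0}},\qquad 0\leq R\leq R_0 .
\end{equation}

\subsection{Proof of Proposition \ref{prop:sob}}
Let $P_j$, $j\geq0$, be a smooth Littlewood--Paley decomposition of the identity, where $P_0$ contains the low frequencies.

\begin{lem}\label{lem:cells}
Let $\cQ$ be a set of cells of a block of mesh $n$, let $g$ be $T$-regular, and put $\mu=g\sum_{Q\in\cQ}\nu_Q$. For $1\leq q\leq\infty$,
\[
\|P_j\Psi_*\mu\|_q\lesssim(\#\cQ)^{1/q}\times
\begin{cases}
n^{d-d/q}\left(\dfrac{2^j+T}{n}\right)^{r}&\text{if }2^j\leq n,\\[2mm]
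2^{j(d-d/q)}&\text{if }2^j>n.
\end{cases}
\]
If $d/2<s<r$ and $T\leq n^{1-s/r}$, then $\|\mu\|_{H^{-s}}\lesssim n^{d/2-s}(\#\cQ)^{1/2}$.
\end{lem}

\begin{proof}
Only the cells that meet $\supp g$ matter. Let $y_Q$ be the image under $\Psi$ of the center of $Q$; these points are separated by $\gtrsim1/n$. Let $k_j$ be the kernel of $P_j$.

Suppose that $2^j\leq n$. Apply Taylor's theorem of order $r$ on $Q$ to the function $u\mapsto g(u)k_j(y-\Psi(u))$. Since $\nu_Q$ annihilates the Taylor polynomial,
\[
|P_j\Psi_*(g\nu_Q)(y)|\lesssim A\,2^{jd}(1+2^j|y-y_Q|)^{-d-1},\qquad A=\left(\frac{2^j+T}n\right)^r .
\]
The sum over $Q$ has $L^1$ norm $\lesssim A\,\#\cQ$ and $L^\infty$ norm $\lesssim An^d$. If $2^j>n$, we simply sum $|k_j|$ against $|\nu_Q|$ and get $L^1$ norm $\lesssim\#\cQ$ and $L^\infty$ norm $\lesssim2^{jd}$. The first claim follows from H\"older's inequality.

For the second claim, $\|\mu\|_{H^{-s}}\lesssim\sum_j2^{-js}\|P_j\Psi_*\mu\|_2$, and this is
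\[
\lesssim(\#\cQ)^{1/2}\left(n^{d/2}\big(n^{-s}+(T/n)^r\big)+\sum_{2^j>n}2^{j(d/2-s)}\right)\lesssim(\#\cQ)^{1/2}n^{d/2-s}.\qedhere
\]
\end{proof}

The lemma holds for any diffeomorphism $\Psi$. Proposition \ref{prop:sob} is the case in which $\Psi$ is the identity, $T=1$, $g=1$ on $[0,1]^d$, and $\cQ$ consists of all the $O(n^d)$ cells of $B$. \qed

\subsection{Proof of Theorem \ref{thm:split}}
Let $T$ be the largest power of $2$ not exceeding $n^\kappa$. Here $\kappa=\kappa(d)>0$ is so small that $\kappa\leq\min\{1/2,\,1-s_0/r\}$ and Lemma \ref{lem:ball} below applies.

\subsubsection{The harmonics of a block}
Let $\Lambda$ be the lattice generated by the edges of a cell of $B$. The points of the dual lattice $\Lambda^*$ are $n/2$-separated. By Poisson summation, the $\Lambda$-periodic extension of $\nu_B$ is
\[
\nu^\circ=\rho\sum_{\xi\in\Lambda^*\setminus\{0\}}c_\xi\,e(\xi\cdot u),\qquad\rho=\frac{J^d}{|Q|}\asymp n^d,\quad|c_\xi|\leq1 .
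\]
For $L=1,2,4,\ldots$, the shell $\Lambda_L=\{\xi\in\Lambda^*:Ln/2\leq|\xi|<Ln\}$ has $O(L^d)$ points.

\begin{lem}\label{lem:orth}
Let $E\subset\Lambda^*\setminus\{0\}$ and let $g_\xi$, $\xi\in E$, be $T$-regular. Then
\[
\Big\|\sum_{\xi\in E}c_\xi\,g_\xi(u)\,e(\xi\cdot u)\Big\|_{H^{-s_0}}^2\lesssim\sum_{\xi\in E}|\xi|^{-d-1}\|g_\xi\|_2^2+n^{-10d}.
\]
\end{lem}

\begin{proof}
The Fourier transform of the sum is $\sum c_\xi\widehat{g_\xi}(\zeta-\xi)$. The parts of its terms with $|\zeta-\xi|<n/4$ have disjoint supports, on which $|\zeta|\geq|\xi|/2$. They give the first term of the bound. Since $|\widehat{g_\xi}(\zeta)|\lesssim_M(1+|\zeta|/T)^{-M}$, the remaining parts add up to $O_M((T/n)^M)$, uniformly in $\zeta$, for every $M>d$. Now use that $T\leq n^{1/2}$ and that $(1+|\zeta|^2)^{-s_0}$ is integrable.
\end{proof}

\subsubsection{The caustic of a harmonic}
In the variable $y=\Psi(u)$, the harmonic $e(\xi\cdot u)$ becomes $e(|\xi|\varphi_\xi(y))$, where $\varphi_\xi(y)=\xi\cdot\Psi^{-1}(y)/|\xi|$. The functions $\varphi_\xi$ belong to a compact analytic family, and $|\nabla\varphi_\xi|\asymp1$ on compact subsets of $\Psi(U)$. Let $A_\xi(y)$ be the restriction of the symmetric form $\nabla^2\varphi_\xi/|\nabla\varphi_\xi|$ to $(\nabla\varphi_\xi)^\perp$, and put
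\[
\Gamma_\xi(y,R)=\det\big(I-R^2A_\xi(y)^2\big)=\prod_{i=1}^{d-1}(1-R^2\alpha_i^2),
\]
where the $\alpha_i$ are the eigenvalues of $A_\xi(y)$. This is a smooth function, with derivatives bounded uniformly in $\xi$.

If $|\Gamma_\xi|\leq\delta$, then some factor has modulus at most $\delta^{1/(d-1)}$. For small $\delta$ this forces $|\alpha_i|\geq1/(2R_0)$, and it confines $R$ to an interval of length $O(\delta^{1/(d-1)})$ around $1/|\alpha_i|$. Therefore
\begin{equation}\label{eq:sublevel}
\big|\{R\in[0,R_0]:|\Gamma_\xi(y,R)|\leq\delta\}\big|\lesssim\delta^{\frac1{d-1}}\qquad\text{for all }\delta>0 .
\end{equation}

Away from the zeros of $\Gamma_\xi$ we have the following bound, proved in Appendix \ref{app}.

\begin{lem}\label{lem:ball}
Let $\kappa$ be small enough in terms of $d$. Let $\xi\in\Lambda^*\setminus\{0\}$, $(c,R)\in Z$, $R\geq1/T$ and $1/T\leq\delta\leq1$. If $a$ is a $T$-regular function of $y$, supported in a fixed compact subset of $\Psi(U)$, and $|\Gamma_\xi(y,R)|\geq\delta$ on $\supp a$, then
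\[
\left|\int_{B(c,R)}a(y)\,e(|\xi|\varphi_\xi(y))\,dy\right|\lesssim|\xi|^{-s_0}\delta^{-1/2}.
\]
\end{lem}

\subsubsection{The decomposition}
Choose a $T$-regular $\chi$ with $0\leq\chi\leq1$, supported in the interior of $B$, and equal to $1$ at the points of $B$ whose distance to $\partial B$ is at least $1/T$. If some side of $B$ is shorter than $2/T$, take $\chi=0$. With $g=\chi g_0$ we have
\[
g_0\nu_B=(1-\chi)g_0\nu_B+g\,\nu^\circ .
\]
Let $\beta$ be a smooth function with $0\leq\beta\leq1$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Put $\beta_1=1-\beta$ and
\[
\beta_\delta(t)=\beta\Big(\frac t{2\delta}\Big)-\beta\Big(\frac t\delta\Big)\quad\Big(\delta=\frac12,\frac14,\ldots,\frac1T\Big),\qquad\beta_*(t)=\beta(Tt).
\]
These functions add up to $1$. We have $|t|\geq\delta$ on $\supp\beta_\delta$. We also have $|t|\leq4\delta$ there if $\delta<1$, and $|t|\leq2/T$ on $\supp\beta_*$.

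For dyadic $L\leq T$, and for $\delta$ equal to one of these values or to $*$, define
\[
\Delta_{L,\delta}(c,R)=\Delta\Big[\rho\sum_{\xi\in\Lambda_L}c_\xi\,g(u)\,\beta_\delta\big(\Gamma_\xi(\Psi(u),R)\big)\,e(\xi\cdot u)\,du\Big](c,R).
\]
All the amplitudes here are $T$-regular. Finally, let
\[
\Delta'=\one_{\{R\geq1/T\}}\sum_{L\leq T}\ \sum_{1/T\leq\delta\leq1}\Delta_{L,\delta},\qquad\Delta''=\Delta_B-\Delta'.
\]

\subsubsection{The bound for $\Delta'$}
Apply \eqref{eq:planch} and Lemma \ref{lem:orth} for each fixed $R$. Then integrate in $R$, using Fubini's theorem and \eqref{eq:sublevel}. This gives
\begin{equation}\label{eq:L2}
\|\Delta_{L,\delta}\|_{L^2(Z)}^2\lesssim n^{2d}\,L^d\,(Ln)^{-d-1}\,\delta^{\frac1{d-1}}=n^{d-1}L^{-1}\delta^{\frac1{d-1}}.
\end{equation}
The error term of Lemma \ref{lem:orth} is absorbed because $L,1/\delta\leq n^{1/2}$. The same bound holds for $\Delta_{L,*}$, with $1/T$ in place of $\delta$.

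For $R\geq1/T$, Lemma \ref{lem:ball} and the triangle inequality give
\begin{equation}\label{eq:Linf}
|\Delta_{L,\delta}(c,R)|\lesssim n^d\,L^d\,(Ln)^{-s_0}\delta^{-1/2}=n^{\frac{d-1}2}L^{\frac{d-1}2}\delta^{-1/2}.
\end{equation}
Put $\gamma=\frac dp-\frac{d-1}2$, which is positive exactly when $p<p_*$. Raising the $L^2$ norm to the power $2/p$ and the $L^\infty$ norm to the power $1-2/p$, we obtain
\[
\|\one_{\{R\geq1/T\}}\Delta_{L,\delta}\|_{L^p(Z)}\lesssim n^{\frac{d-1}2}\,L^{-\gamma}\,\delta^{\frac\gamma{d-1}}.
\]
The sums over dyadic $L\geq1$ and $\delta\leq1$ converge. This proves the bound for $\Delta'$.

\subsubsection{The bounds for $\Delta''$}
For $R<1/T$ we have $\Delta''=\Delta_B$. By \eqref{eq:planch} and Lemma \ref{lem:cells}, the $L^2$ norm over this region is $\lesssim n^{\frac{d-1}2}T^{-1/2}$. For $R\geq1/T$,
\[
\Delta''=\Delta[(1-\chi)g_0\nu_B]+\Delta\Big[\rho\,g\sum_{|\xi|\geq Tn}c_\xi\,e(\xi\cdot u)\Big]+\sum_{L\leq T}\Delta_{L,*}.
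\]
We bound the three terms in $L^2(Z)$.
\begin{itemize}
\item The function $1-\chi$ vanishes on all but $O(n^d/T)$ cells of $B$. By Lemma \ref{lem:cells} and \eqref{eq:planch}, the first term has norm $\lesssim n^{\frac{d-1}2}T^{-1/2}$.
\item We have $\sum_{|\xi|\geq Tn}|\xi|^{-d-1}\lesssim n^{-d-1}T^{-1}$. By Lemma \ref{lem:orth} and \eqref{eq:planch}, the second term has norm $\lesssim n^{\frac{d-1}2}T^{-1/2}$.
\item By \eqref{eq:L2}, the third term has norm $\lesssim n^{\frac{d-1}2}T^{-\frac1{2(d-1)}}$.
\end{itemize}
The $L^2$ bound follows with $\eta=\kappa/(2(d-1))$.

Each $\nu_Q$ has total mass zero. So only the cells whose image meets $\partial B(c,R)$ contribute to $\Delta_B(c,R)$, and there are $O(n^{d-1})$ of them. By \eqref{eq:Linf}, $|\Delta'|\lesssim n^{\frac{d-1}2}T^{d/2}\leq n^{d-1}$. Hence $|\Delta''|\lesssim n^{d-1}$. \qed

\subsection{Proof of Proposition \ref{prop:LS}}
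Interpolating with the trivial case $q=2$, we see that \eqref{eq:LS} holds with any $q\in[2,p_*]$ in place of $p_*$. By conjugation and scaling it holds for both signs of $t$ and on any fixed time interval away from $0$. We claim that
\begin{equation}\label{eq:LSball}
\|(P_jf)*\one_{B(0,R)}\|_{L^q(\R^d\times[0,R_0])}\lesssim2^{-j(s_0-\varepsilon)}\|P_jf\|_q .
\end{equation}

First let $1\leq R\leq2$; we may assume $j\geq1$. The Fourier transform of $\one_{B(0,R)}$ is $R^{d/2}|\zeta|^{-d/2}J_{d/2}(2\pi R|\zeta|)$, with $J_{d/2}$ the Bessel function. Hankel's expansion writes it, for $|\zeta|\gtrsim1$, as a finite sum of terms
\[
C\,R^{\frac{d-1}2-k}\,|\zeta|^{-s_0-k}\,e(\pm R|\zeta|),\qquad k\geq0,
\]
plus a remainder that is $O(|\zeta|^{-M})$ together with its derivatives up to order $d+1$, for $M$ as large as we wish. Local smoothing bounds the main terms. The remainder, localized to $|\zeta|\asymp2^j$, has a kernel with $L^1$ norm $O(2^{-js_0})$. This proves \eqref{eq:LSball} for $1\leq R\leq2$.

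By scaling, a dyadic range $R\asymp R_1$ with $2^{-j}\leq R_1\leq R_0$ contributes $\lesssim R_1^{d+1/q}(R_12^j)^{-s_0+\varepsilon}\|P_jf\|_q$. By Young's inequality, the range $R\leq2^{-j}$ contributes $\lesssim2^{-jd}\|P_jf\|_q$. Since $d>s_0$, these bounds add up to \eqref{eq:LSball}.

Now apply \eqref{eq:LSball} to $f=\Psi_*(g_0\nu_B)$, and use Lemma \ref{lem:cells} with $T=1$:
\[
\|\Delta_B\|_{L^q(Z)}\lesssim\sum_{2^j\leq n}n^{d-r}\,2^{j(r-s_0+\varepsilon)}+\sum_{2^j>n}n^{d/q}\,2^{j\left(\frac{d-1}2-\frac dq+\varepsilon\right)}.
\]
We have $r>s_0$ and $d/q>(d-1)/2$. So for small $\varepsilon$ both sums are $\lesssim n^{\frac{d-1}2+\varepsilon}$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Since $N\asymp n^d$, by \eqref{eq:decomp} it suffices to prove, for each piece $F$ and each block $B$, that
\begin{equation}\label{eq:goal}
\int_{-1}^1\int_{\Sph^d}\big|(\Phi_F)_*\nu_B(C(v,t))\big|^p\,d\sigma(v)\,dt\lesssim n^{\frac{d-1}2p}.
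\end{equation}

Let $R_0=\sqrt{d+1}$. Every $v\in\Sph^d$ has a coordinate with $|v_i|\geq1/R_0$. Hence every pair $(v,t)$ satisfies $|t-\langle v,P\rangle|\geq1/R_0$ for at least one of the $2(d+1)$ poles $P=\pm e_i$. It is enough to integrate over the pairs belonging to one pole. We take coordinates in which $P=e_{d+1}$, and write $v=(v',v_{d+1})$ and $\Omega=t-v_{d+1}$.

Stereographic projection from $P$ is given by $x=(2y,|y|^2-1)/(1+|y|^2)$. It turns the inequality $\langle x,v\rangle\geq t$ into
\[
\Omega|y|^2-2\,y\cdot v'+t+v_{d+1}\leq0 .
\]
Depending on the sign of $\Omega$, this describes the inside or the outside of the ball with
\[
c=\frac{v'}\Omega,\qquad R=\frac{\sqrt{1-t^2}}{|\Omega|},
\]
and $(c,R)\in Z$ because $|\Omega|\geq1/R_0$.

Let $\Psi$ be $\Phi_F$ followed by this projection. Its domain $U$ is a neighborhood of $[0,1]^d$ with $\Phi_F^{-1}(P)$ removed. The hypotheses of Section \ref{sec:general} hold, and $\Psi$ does not depend on $N$. As $\nu_B$ has total mass zero, for almost every cap
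\[
|(\Phi_F)_*\nu_B(C(v,t))|=|\Delta_B(c,R)| .
\]
The pair $(v,t)$ is recovered from $(c,R)$ and the sign of $\Omega$ by
\begin{gather*}
v'=\Omega c,\qquad v_{d+1}=\frac\Omega2(|c|^2-R^2-1),\qquad t=\frac\Omega2(|c|^2-R^2+1),\\
\Omega^{-2}=|c|^2+\frac14(|c|^2-R^2-1)^2 .
\end{gather*}
Since $|\Omega|\leq2$, only the compact subset of $Z$ where the last expression is at least $1/4$ occurs. There the two inverse maps are smooth, with bounded Jacobians. By the area formula, the integral in \eqref{eq:goal} over the pairs belonging to $P$ is $\lesssim\|\Delta_B\|_{L^p(Z)}^p$. Corollary \ref{cor:flat} finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm:sob}}
Let $g$ be a fixed cutoff that equals $1$ near $[0,1]^d$ and is supported in the domain of $\Phi_F$. Since $s<d/2+1\leq r$, Proposition \ref{prop:sob} gives
\[
\Big|\int f\circ\Phi_F\,d\nu_B\Big|\leq\|\nu_B\|_{H^{-s}}\,\|g\cdot(f\circ\Phi_F)\|_{H^s}\lesssim n^{d-s}\|f\|_{H^s(\Sph^d)} .
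\]
Since $d/2<s\leq d$, we also have $|\int f\,d\nu_0|\lesssim\|f\|_\infty\lesssim n^{d-s}\|f\|_{H^s}$. The first claim follows from \eqref{eq:decomp} on dividing by $N$.

By \cite[Section 5]{BSSW}, for $0<\alpha<2$ the deficit $E_\alpha(X)$ equals the squared worst case error of $X$ for an equivalent norm on $H^{(d+\alpha)/2}(\Sph^d)$. This gives the second claim. \qed

\appendix

\section{A uniform stationary phase estimate}\label{app}

We prove Lemma \ref{lem:ball}. Write $\lambda=|\xi|\geq n/2$, $\varphi=\varphi_\xi$ and $k=d-1$. Put
\[
\epsilon=\lambda^{-\frac12+\vartheta},\qquad\vartheta=\frac1{4(k+3)} .
\]
Below, $T^{O(1)}$ denotes a power of $T$ whose exponent depends only on $d$. We take $\kappa$ so small that each of the finitely many such powers is at most $\lambda^{\vartheta}$.

\subsection*{Reduction to the boundary}
Let $Y=\nabla\varphi/(2\pi i|\nabla\varphi|^2)$, so that $Y\cdot\nabla e(\lambda\varphi)=\lambda\,e(\lambda\varphi)$. Define $a_0=a$ and $a_{j+1}=\dv(a_jY)$. Then
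\[
a\,e(\lambda\varphi)=\frac1\lambda\dv\Big(\sum_{j<M}(-\lambda)^{-j}a_j\,Y\,e(\lambda\varphi)\Big)+(-\lambda)^{-M}a_M\,e(\lambda\varphi).
\]
The last term is $O((T/\lambda)^M)$, which is negligible for large $M$. By the divergence theorem it suffices to prove that
\begin{equation}\label{eq:sphereint}
\left|\int_{\Sph^k}b(\omega)\,e(\lambda f(\omega))\,d\omega\right|\lesssim\lambda^{-k/2}(R^k\delta)^{-1/2},\qquad f(\omega)=\varphi(c+R\omega).
\end{equation}
Here $b$ is $T$-regular, and $c+R\omega\in\supp a$ on its support. Indeed, the integral in the lemma is $R^k/\lambda$ times such an integral, and $R^{k/2}\lesssim1$. The derivatives of $f$ are uniformly bounded on a neighborhood of fixed size of $\supp b$.

\subsection*{The nonstationary part}
Let $\psi$ be a radial cutoff that equals $1$ on the unit ball and $0$ outside the ball of radius $2$. On the support of $b\,(1-\psi(\nabla f/\epsilon))$ we have $|\nabla f|\geq\epsilon$, and the derivatives of order $j$ of this amplitude are $O(\epsilon^{-j})$. Each integration by parts gains a factor $(\lambda\epsilon^2)^{-1}=\lambda^{-2\vartheta}$. So this part is $O(\lambda^{-M})$ for every $M$.

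\subsection*{The critical points}
The spherical gradient of $f$ is $R$ times the tangential part of $\nabla\varphi$, and the spherical Hessian is
\[
R^2\,\nabla^2\varphi|_{\omega^\perp}-R\,\langle\nabla\varphi,\omega\rangle\,I .
\]
Suppose that $\omega\in\supp b$ and $|\nabla f(\omega)|\leq2\epsilon$. Then $\omega=\pm\nabla\varphi/|\nabla\varphi|+O(\epsilon T)$, and the determinant of the Hessian is
\[
R^k|\nabla\varphi|^k\big(\det(RA_\xi\mp I)+O(\epsilon T)\big).
\]
The numbers $\det(RA_\xi-I)$ and $\det(RA_\xi+I)$ are bounded, and their product is $\pm\Gamma_\xi$. So each has modulus $\gtrsim\delta$. The determinant of the Hessian therefore has modulus $\gtrsim R^k\delta\geq T^{-d}$, and the inverse of the Hessian has norm $O(T^d)$.

By the quantitative inverse function theorem, there is a critical point $z$ of $f$ at distance $O(\epsilon T^d)$ from $\omega$, whose Hessian $H$ satisfies $|\det H|\gtrsim R^k\delta$. Two different points $z$ of this kind are at distance $\gtrsim T^{-d}$. Hence the support of $b\,\psi(\nabla f/\epsilon)$ is covered by disjoint balls of radius $h=C\epsilon T^d$ centered at such points.

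The number of these points is bounded. To see this, let $V\subset\Psi(U)$ be a fixed finite union of closed boxes whose interior contains all the admissible supports. The set of $(\theta,c,R,\omega)\in\Sph^{k}\times Z\times\Sph^k$ such that
\[
c+R\omega\in V,\qquad\omega\wedge\nabla(\theta\cdot\Psi^{-1})(c+R\omega)=0
\]
is compact and semianalytic. By Gabrielov's theorem \cite[Theorem 3.14]{BM}, the number of connected components of its fibers over $(\theta,c,R)$ is bounded. Each $z$ is an isolated point of the fiber over $(\xi/|\xi|,c,R)$, so it is one of these components.

\subsection*{The contribution of one critical point}
In normal coordinates $x$ at $z$ we have
\[
f=f(z)+\tfrac12Hx\cdot x+O(|x|^3),\qquad\nabla f=Hx+O(|x|^2).
\]
If $C$ is large, $\psi(Hx/\epsilon)$ is supported in $|x|\leq h$. On this ball, replace the integrand, including the volume element, by
\[
b(z)\,\psi(Hx/\epsilon)\,e\big(\lambda f(z)+\tfrac\lambda2Hx\cdot x\big).
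\]
The pointwise error is $O(Th+h^2/\epsilon+\lambda h^3)=O(\lambda\epsilon^3T^{O(1)})$. Its integral is
\[
O(\lambda\,\epsilon^{k+3}\,T^{O(1)})=O(\lambda^{-\frac k2-\frac14}\,T^{O(1)})=O(\lambda^{-k/2}).
\]
The Fourier transform of $e(\frac\lambda2Hx\cdot x)$ has constant modulus $\lambda^{-k/2}|\det H|^{-1/2}$. The $L^1$ norm of the Fourier transform of $\psi(Hx/\epsilon)$ equals $\|\widehat\psi\|_1$. By Parseval's formula, the new integral is $O(\lambda^{-k/2}(R^k\delta)^{-1/2})$. Adding over the boundedly many critical points gives \eqref{eq:sphereint}. \qed

\end{document}
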